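\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rank}{Rank}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\diag}{diag}

\title{Halmos's similarity problem for finite rank perturbations}
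\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Halmos asked whether every polynomially bounded operator in a Hilbert space is similar to a contraction, and Pisier showed that this is false in general. Here it is proved to be true for all finite rank perturbations of contractions. More generally, if two polynomially bounded operators differ by finite rank, then the difference of their functional calculi is completely bounded. Consequently, an evolution equation whose energy balance contains finitely many boundary terms has a non-increasing equivalent energy if and only if its generator has a bounded functional calculus on the half-plane. The proof brings the resolvent difference and its reflection locally into a block normal form. Both assumptions are sharp: no decay of the singular values can replace finite rank, and a power bounded rank one perturbation of a normal contraction need not be similar to a contraction.
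\end{abstract}

\maketitle

\section{Introduction}

Many linear evolution equations conserve or dissipate energy in the interior and exchange it with the outside through finitely many boundary values. Differential operators on intervals and on finite metric graphs are the standard examples. The boundary terms can have either sign, and then the usual scalar product says nothing about stability. One would like to know when another, equivalent scalar product makes the evolution contractive. After a Cayley transform this asks when a \emph{finite rank perturbation of a contraction} is \emph{similar to a contraction}.

By von Neumann's inequality, an operator $T$ which is similar to a contraction is \emph{polynomially bounded}, that is,
\begin{equation}\label{eq:pb}
\norm{p(T)}\leq M\sup_{|z|\leq 1}|p(z)|\quad\hbox{for all polynomials } p.
\end{equation}
The main result of this article, Theorem~\ref{thm:main}, is that \eqref{eq:pb} is also sufficient for every finite rank perturbation of a contraction. There is no assumption on the spectrum, on the contraction or on the form of the perturbation.

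\subsection{The theory of similarity to contractions}
Sz.-Nagy proved that an invertible operator with bounded positive and negative powers is similar to a unitary one \cite{SzN47}, and that a compact power bounded operator is similar to a contraction \cite{SzN59}. Compactness cannot be dropped, as Foguel showed \cite{Fog64}, and Lebow found that Foguel's operator violates \eqref{eq:pb}, see \cite{Leb68}. The sufficiency of \eqref{eq:pb} became the sixth of Halmos's ten problems \cite{Hal70}. Paulsen characterized similarity to a contraction by the analogue of \eqref{eq:pb} for matrix polynomials \cite{Pau84a,Pau84b}, and Pisier constructed a polynomially bounded operator for which this analogue fails \cite{Pis97}.

It remains to find out in which classes Halmos's question has a positive answer. For $n\times n$ matrices Bourgain proved that the condition number of the similarity is $O(M^4\log n)$, see \cite{Bou86}. The answer is positive for scalar Foguel--Hankel operators, see \cite{Bou86,AP96,DP97}, and, in continuous time, for bounded analytic semigroups, see \cite{LeM98}. Particular low rank perturbations of isometries are studied in \cite{Nak86,CT04}. Resolvent criteria for similarity to normal operators hold for contractions with finite defects \cite{BN99}, and fail for rank one perturbations of unitary operators \cite{NT02}. To our knowledge, Halmos's question has been undecided for finite rank perturbations of contractions, even for rank one perturbations of unitary operators.

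\subsection{Some features of finite rank perturbations}
Let $T-T_0$ have rank $r$. Then the difference $p(T)-p(T_0)$ can have arbitrarily large rank, so results on matrices do not apply to it. What keeps its rank is the resolvent difference
\[
F(z)=(1-zT)^{-1}-(1-zT_0)^{-1},\quad\hbox{and}\quad p(T)-p(T_0)=\int_{\IT}p(\overline z)F(z)\,dm(z)
\]
if both spectra lie in the open unit disc $\ID$. Here $m$ is the normalized arc length on $\IT=\partial\ID$.

One cannot take absolute values in this integral. For $T=s\in(0,1)$ and $T_0=0$ in $\IC$, the $L^1$-norm of $F(z)=sz/(1-sz)$ grows like $|\log(1-s)|$. The remedy is to add an antiholomorphic function, which does not change the integral if $p(0)=0$. In the example $F+\overline F+1$ is a Poisson kernel. We call such an antiholomorphic companion a \emph{reflection}. In general, polynomial boundedness provides reflections, but they have no reason to be of small rank. So the finite rank seems to be lost at the point where it is needed.

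\subsection{Normal forms and a localized reflection}
The approach has some resemblance to Hussein's analysis of Laplacians on finite metric graphs \cite{Hus20}. There the boundary conditions are given by a pair of matrices. The quasi-Weierstrass normal form \cite{BIT12} splits both of them, in a common frame, into two blocks. A $C_0$-semigroup is generated exactly if the nilpotent block vanishes, that is, if the Cayley transform of the pair is bounded at infinity. The change of frame induces a reflection which in general cannot be used on the whole graph. It is therefore localized near the vertices, and this gives an equivalent scalar product in which the energy method works.

Here the pair is formed by a matrix function $h$ of bounded rank and a reflection $k$. As the pair is no longer constant, no single normal form is available, and the splitting is done one dimension at a time. Where $h$ and $k$ have a common dominant entry in some frame, the corresponding invertible block is split off from both. This produces a reflection of rank one for a rank one part of $h$, and a remainder of smaller rank. The frame has to be changed from time to time, and the main work is to show that the cost of these changes is summable. The outcome is Proposition~\ref{prop:key}.

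Several ideas are borrowed. The splitting is Wedderburn's rank reduction \cite{Wed34}. Brownian stopping times were used for the similarity problem in \cite{Bou86,Pis97}, and the summation is of the kind known from corona decompositions. Lemma~\ref{lem:form} is a version of the estimates for normalized Cauchy transforms by Aleksandrov \cite{Ale89} and Poltoratski \cite{Pol03}. Unlike in \cite{Hus20}, the new scalar product is not explicit, because it is obtained from Paulsen's theorem.

\subsection{Structure and outline}
Section~\ref{sec:pb} recalls the theorems of Paulsen and Bourgain on which the proof rests. Section~\ref{sec:key} contains the estimate for matrix functions of bounded rank. The similarity theorem and its application to boundary conditions are given in Section~\ref{sec:main}. Section~\ref{sec:sharp} shows that the assumptions cannot be relaxed.

\section{Polynomially bounded operators}\label{sec:pb}

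\subsection{Matrix norms and functional calculi}
For a matrix $X$, the operator norm is denoted by $\norm X$, the trace norm by $\norm X_1$, and the Hilbert--Schmidt norm by $|X|$. The latter belongs to the scalar product $\langle X,Y\rangle=\tr XY^*$. One has $|\tr XY|\leq\norm X\norm Y_1$ and $|X|\leq \norm X_1$, and
\begin{equation}\label{eq:norms}
\norm X_1\leq\sqrt r\,|X|,\qquad |X|\leq\sqrt r\,\norm X\qquad\hbox{if }\Rank X\leq r.
\end{equation}

Let $T$ be a bounded operator in a complex Hilbert space $\cH$, and let $M(T)\geq1$ be the least constant in \eqref{eq:pb}. If it is finite, then $\sigma(T)\subset\overline\ID$, and $p\mapsto p(T)$ extends to the disc algebra $A(\ID)$ with the same bound. For an $n\times n$ matrix polynomial $P$ one sets $P(T)=(P_{ij}(T))$, an operator in $\cH^n$, and $\norm P_\infty=\sup_{\IT}\norm P$. Let $M_{cb}(T)$ be the least constant with $\norm{P(T)}\leq M_{cb}(T)\norm P_\infty$ for all $n$ and all $P$.

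\begin{theorem}[Paulsen \cite{Pau84a,Pau84b}]\label{thm:paulsen}
The operator $T$ is similar to a contraction if and only if $M_{cb}(T)<\infty$. In this case $M_{cb}(T)$ is the minimum of $\norm S\norm{S^{-1}}$ over all invertible $S$ with $\norm{STS^{-1}}\leq1$.
\end{theorem}

\subsection{A Hilbert--Schmidt estimate}
Bounded operators from the disc algebra to a Hilbert space are $2$-summing. Explicitly, this reads as follows.

\begin{theorem}[Bourgain \cite{Bou84}]\label{thm:bourgain}
There is an absolute constant $K$ such that, for every bounded linear map $u\colon A(\ID)\to\cH$ and all $\varphi_1,\dots,\varphi_n\in A(\ID)$,
\[
\sum_i\norm{u\varphi_i}^2\leq K^2\norm u^2\sup_{\IT}\sum_i|\varphi_i|^2 .
\]
\end{theorem}

The next lemma is a consequence of the kind used in \cite{Bou86}.

\begin{lemma}[Hilbert--Schmidt estimate]\label{lem:HS}
If $T$ is polynomially bounded, then $\norm{P(T)}\leq K^2M(T)^2\sup_{\IT}|P|$ for all matrix polynomials $P$.
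\end{lemma}

\begin{proof}
Let $M=M(T)$ and $\kappa=\sup_\IT\sum_i|\varphi_i|^2$. Theorem~\ref{thm:bourgain} with $u\varphi=\varphi(T)x$ gives the first of the estimates
\begin{equation}\label{eq:rowcol}
\sum_i\norm{\varphi_i(T)x}^2\leq K^2M^2\kappa\norm x^2,\qquad
\Big\|\sum_i\varphi_i(T)x_i\Big\|^2\leq K^2M^2\kappa\sum_i\norm{x_i}^2 .
\end{equation}
The second follows by duality from the first one for $T^*$.

Let $\varepsilon>0$. By the Fej\'er--Riesz theorem there are polynomials $\beta_j$ without zeros in $\overline\ID$ such that $|\beta_j|^2=\sum_i|P_{ij}|^2+\varepsilon$ on $\IT$. Then $q_{ij}=P_{ij}/\beta_j\in A(\ID)$ and $\sum_i|q_{ij}|^2\leq1$ on $\IT$. With $\kappa'=\sup_\IT|P|^2+n\varepsilon$, the two estimates in \eqref{eq:rowcol} yield
\[
\sum_i\Big\|\sum_j\beta_j(T)q_{ij}(T)x_j\Big\|^2\leq K^2M^2\kappa'\sum_{i,j}\norm{q_{ij}(T)x_j}^2\leq K^4M^4\kappa'\sum_j\norm{x_j}^2 .
\]
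It remains to let $\varepsilon\to0$.
\end{proof}

\section{Matrix functions of bounded rank and their reflections}\label{sec:key}

\subsection{Harmonic measure and the main estimate}
Let $(Z_t)$ be a planar Brownian motion, and let $\IE_z$ be the expectation for $Z_0=z$. For a bounded open set $D\subset\IC$ let $\tau_D=\inf\{t\geq0\colon Z_t\notin D\}$. For a function $u$ and a stopping time $\gamma$ one writes
\[
u_\gamma=u(Z_\gamma),\qquad \IE^D_zu=\IE_z\,u_{\tau_D}.
\]
So $\IE_z^D$ is integration against harmonic measure if $z\in D$, and evaluation at $z$ otherwise. Only the strong Markov property and optional stopping are needed: if $u$ is harmonic near $\overline D$, $z\in D$, and $\gamma\leq\gamma'\leq\tau_D$, then $u_\gamma$ is the conditional expectation of $u_{\gamma'}$ given the past up to $\gamma$.

For matrix functions $p$ and $h$ which are continuous on $\overline D$, set
\[
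\Lambda_D[h](z)=\IE_z^D\tr(ph)-\tr(ph)(z).
\]
This vanishes for $z\notin D$.

\begin{proposition}[Main estimate]\label{prop:key}
For every $r\in\IN_0$ there is a constant $c_r$ with the following property. Let $n\in\IN$, let $\Omega\subset\IC$ be bounded and open, and let $h,k,p$ be $n\times n$ matrix functions near $\overline\Omega$. Assume that $h$ is holomorphic, that $k$ and $p$ are antiholomorphic, and that $\Rank h\leq r$ and $\norm p\leq1$ on $\overline\Omega$. Then
\[
|\Lambda_\Omega[h](z)|\leq c_r\,\IE^\Omega_z|h+k|\quad\hbox{for all }z\in\Omega .
\]
\end{proposition}

The point is that $c_r$ does not depend on $n$, although $k$ may have any rank. The proof is by induction on $r$, starting with $c_0=0$, and it is completed in Subsection~\ref{subsec:proofkey}. Until then let $r\geq1$, assume that the proposition holds for $r-1$, let $\Omega,h,k,p$ be as stated, and set
\[
\mu=h+k .
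\]
One may assume that $\mu$ has no zeros on $\overline\Omega$. Indeed, $h,k,p$ can be replaced by the $(n+1)\times(n+1)$ matrices $h\oplus0$, $k\oplus\varepsilon$, $p\oplus0$, and one lets $\varepsilon\to0$ at the end.

\subsection{Splitting off an invertible block}
For unit vectors $\xi,\zeta\in\IC^n$ and $0<c\leq1$, set $\ell(X)=\xi^*X\zeta$ and
\[
\Gamma=\Gamma(\xi,\zeta,c)=\{X\colon|\ell(X)|\geq c|X|>0\},\qquad
\Psi(X)=\frac{X\zeta\,\xi^*X}{\ell(X)}\quad\hbox{if }\ell(X)\neq0.
\]
The set $\Gamma$ is invariant under multiplication by non-zero scalars. The map $\Psi$ is holomorphic and odd. In frames starting with $\xi$ and $\zeta$, the matrix $X-\Psi(X)$ is the Schur complement of the entry $\ell(X)$, bordered by zeros.

\begin{lemma}[Rank reduction]\label{lem:pivot}
Let $D\subset\Omega$ be open, and assume that $h$ and $k$ map $\overline D$ into $\Gamma(\xi,\zeta,c)$. Then
\[
|\Lambda_D[h](z)|\leq c^{-2}(6+4c_{r-1})\,\IE_z^D|\mu|\quad\hbox{for all }z\in D.
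\]
\end{lemma}

\begin{proof}
For $X,Y\in\Gamma$ one has
\[
\Psi(X)-\Psi(Y)=\frac{(X-Y)\zeta\xi^*X+Y\zeta\xi^*(X-Y)}{\ell(X)}+\Psi(Y)\,\frac{\ell(Y-X)}{\ell(X)} .
\]
One may assume $|X|\geq|Y|$. Since $\norm{X\zeta\xi^*Y}_1\leq|X||Y|$ for any two matrices, it follows that
\[
\norm{\Psi(X)-\Psi(Y)}_1\leq3c^{-2}|X-Y| .
\]
Near $\overline D$ the function $h_1=\Psi(h)$ is holomorphic and $k_1=\Psi(k)$ is antiholomorphic. Taking $X=h$ and $Y=-k$ gives
\begin{equation}\label{eq:lip}
\norm{h_1+k_1}_1\leq3c^{-2}|\mu|\quad\hbox{on }\overline D .
\end{equation}
The functions $\tr(p(z)h_1)$ and $\tr((p-p(z))k_1)$ are harmonic, and the second one vanishes at $z$. Hence
\[
\Lambda_D[h_1](z)=\IE_z^D\tr\big((p-p(z))(h_1+k_1)\big),
\]
and by \eqref{eq:lip} the modulus of this is at most $6c^{-2}\,\IE_z^D|\mu|$.

The kernel of $h-h_1$ contains the kernel of $h$ and the vector $\zeta$, while $h\zeta\neq0$. So $\Rank(h-h_1)\leq r-1$ on $\overline D$. Moreover $|(h-h_1)+(k-k_1)|\leq4c^{-2}|\mu|$ by \eqref{eq:lip}. The induction hypothesis gives $|\Lambda_D[h-h_1](z)|\leq4c^{-2}c_{r-1}\,\IE_z^D|\mu|$.
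\end{proof}

\subsection{A local normal form}
Near a given point the pair $(h,k)$ is governed by one scalar function with positive real part. Fix $z\in\Omega$, and set
\begin{gather*}
\delta=\frac1{12\sqrt r},\qquad\eta=\frac\delta4,\qquad b=|\mu(z)|,\qquad e=\frac{\mu(z)}b,\\
a=\frac{h(z)-k(z)}2,\qquad L=|a|+b .
\end{gather*}
Let $\phi$ be the holomorphic function $\frac12(\langle h,e\rangle+\langle e,k\rangle)$ plus the imaginary constant for which $\phi(z)=b/2$. Then
\[
\sigma:=\phi+\overline\phi=\Re\langle\mu,e\rangle .
\]
Define a holomorphic function $w$ and an antiholomorphic function $\widetilde w$ by
\begin{equation}\label{eq:form}
h=a+\phi\,e+w,\qquad k=-a+\overline\phi\,e+\widetilde w .
\end{equation}
Both vanish at $z$, and $w+\widetilde w=\mu-\sigma e$. Where $\sigma>0$, set $f=(w+\widetilde w)/\sigma$ and $g=w-\phi f$. Since $\Re\langle f,e\rangle=0$, one has there
\begin{equation}\label{eq:fg}
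w=\phi f+g,\qquad\widetilde w=\overline\phi f-g,\qquad|\mu|^2=\sigma^2(1+|f|^2).
\end{equation}
Finally, let $D$ be the open subset of $\Omega$ on which
\[
\sigma>0,\qquad|f|<\eta,\qquad|g|<\delta|\phi| .
\]
It contains $z$.

\begin{lemma}[Local normal form]\label{lem:form}
On $\overline D$ one has $0<\sigma\leq|\mu|\leq2\sigma$ and $|w|,|\widetilde w|\leq2\delta|\phi|$. For every stopping time $\gamma\leq\tau_D$,
\begin{equation}\label{eq:means}
\IE_z\sigma_\gamma=b\qquad\hbox{and}\qquad\IE_z\Big[\sigma_\gamma\frac{|g_\gamma|^2}{|\phi_\gamma|^2}\Big]\leq\eta^2b .
\end{equation}
\end{lemma}

\begin{proof}
On $D$ the pointwise estimates follow from \eqref{eq:fg}. They extend to $\overline D$, and $\sigma$ stays positive there because $\mu$ has no zeros. The first part of \eqref{eq:means} holds since $\sigma$ is harmonic.

The function $\langle w,\widetilde w\rangle/\phi$ is holomorphic near $\overline D$ and vanishes at $z$. By \eqref{eq:fg},
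\[
\frac{\langle w,\widetilde w\rangle}\phi=\phi|f|^2+\big(\langle g,f\rangle-\langle f,g\rangle\big)-\frac{|g|^2}\phi ,
\]
and the bracket is purely imaginary. Hence $\sigma|f|^2-\sigma|g|^2/|\phi|^2$ is harmonic near $\overline D$ and zero at $z$. So the second expectation in \eqref{eq:means} equals $\IE_z[\sigma_\gamma|f_\gamma|^2]\leq\eta^2b$.
\end{proof}

In \eqref{eq:form} the term $a$ dominates if $|\phi|$ is small, and the term with $e$ dominates if $|\phi|$ is large. Accordingly, consider
\begin{gather*}
D_1=D\cap\{|\phi|<\delta L\},\qquad D_2=D\cap\{|\phi|<4L/\delta\},\\
D_3=D\cap\{|\phi|>L/\delta\}.
\end{gather*}

\begin{lemma}[Common frames]\label{lem:frames}
Let $j=1$ and $z\in D_1$, or let $j=3$ and $D_3\neq\emptyset$. Then there are unit vectors $\xi,\zeta$ such that $h$ and $k$ map $\overline{D_j}$ into $\Gamma(\xi,\zeta,1/(5\sqrt r))$.
\end{lemma}

\begin{proof}
We first find a matrix $X$ with $\Rank X\leq r$ and $|X|\geq3/4$ such that, at each point of $\overline{D_j}$, both $h$ and $k$ are non-zero multiples of matrices within distance $6\delta$ of $X$.

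If $z\in D_1$, then $b/2<\delta L$, and hence $|a|>(1-2\delta)L$. Since $h(z)=a+\frac b2e$, the matrix $X=h(z)/L$ satisfies $|X|\geq1-3\delta\geq3/4$. On $\overline{D_1}$, Lemma~\ref{lem:form} gives $|h-a|,|k+a|\leq2\delta L$. So $h/L$ and $-k/L$ are within distance $3\delta$ of $X$.

On $\overline{D_3}$ one has $|a|\leq\delta|\phi|$, so that $h/\phi$ and $k/\overline\phi$ are within distance $3\delta$ of the unit vector $e$. Here one takes for $X$ any value of $h/\phi$ on $D_3$.

In both cases choose $\xi,\zeta$ with $\ell(X)=\norm X\geq|X|/\sqrt r$, see \eqref{eq:norms}. If $|Y-X|\leq6\delta$, then $|Y-X|\leq2|X|/(3\sqrt r)$. Therefore $|\ell(Y)|\geq|X|/(3\sqrt r)$ and $0<|Y|\leq5|X|/3$, which proves the claim.
\end{proof}

\subsection{Localization}
The Brownian path is now followed through $D_1$, $D_2$ and $D_3$. The second estimate below says that the mass which survives this passage is either halved or paid for by an increase of the mean of $|\mu|$.

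\begin{lemma}[One step]\label{lem:step}
There are constants $K_1,K_2$, depending only on $r$, such that for every $z\in\Omega$ there is a stopping time $\gamma\leq\tau_\Omega$ with
\begin{gather}
|\Lambda_\Omega[h](z)|\leq K_1|\mu(z)|+\IE_z\big|\Lambda_\Omega[h](Z_\gamma)\big|,\label{eq:stepa}\\
\IE_z\big[|\mu_\gamma|;\,Z_\gamma\in\Omega\big]\leq\tfrac12|\mu(z)|+K_2\big(\IE_z|\mu_\gamma|-|\mu(z)|\big).\label{eq:stepb}
\end{gather}
\end{lemma}

\begin{proof}
Let $\gamma_0=0$, let $\gamma_j$ be the first time $t\geq\gamma_{j-1}$ with $Z_t\notin D_j$ for $j=1,2,3$, and set $\gamma=\gamma_3$. Then $\gamma\leq\tau_D$, and by the strong Markov property
\begin{equation}\label{eq:split}
\Lambda_\Omega[h](z)=\sum_{j=1}^3\IE_z\,\Lambda_{D_j}[h](Z_{\gamma_{j-1}})+\IE_z\,\Lambda_\Omega[h](Z_\gamma).
\end{equation}

For $j=1$ and $j=3$, the term in \eqref{eq:split} is either zero or covered by Lemmas~\ref{lem:pivot} and~\ref{lem:frames}. Its modulus is at most
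\[
25r(6+4c_{r-1})\,\IE_z|\mu_{\gamma_j}|\leq50r(6+4c_{r-1})\,b ,
\]
where Lemma~\ref{lem:form} has been used in the last step.

For $j=2$, note that $|h|\leq9L/\delta$ on $\overline{D_2}$. By \eqref{eq:norms} this gives $|\Lambda_{D_2}[h]|\leq18\sqrt rL/\delta$. Furthermore, $\Lambda_{D_2}[h](Z_{\gamma_1})$ vanishes unless $Z_{\gamma_1}\in D_2\setminus D_1$, and then $|\phi_{\gamma_1}|\geq\delta L$. Consider the Cayley transform
\[
\mathfrak s=\frac{\phi-\delta L}{\phi+\delta L}.
\]
Near $\overline D$ one has $\Re\phi>0$, so $1+\Re\mathfrak s$ is positive and harmonic there. It is at least $1$ where $|\phi|\geq\delta L$, and at most $b/(\delta L)$ at $z$. Hence the event $|\phi_{\gamma_1}|\geq\delta L$ has probability at most $b/(\delta L)$, and the term with $j=2$ is bounded by $18\sqrt r\,\delta^{-2}b$. This proves \eqref{eq:stepa}.

If $Z_\gamma\in\Omega$, then $Z_\gamma$ lies in $\partial D\cap\Omega$ or in $D$. So one of the events
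\[
E_1=\{|f_\gamma|=\eta\},\qquad E_2=\{|g_\gamma|=\delta|\phi_\gamma|\},\qquad E_3=\{Z_\gamma\in D\}
\]
occurs. On $E_1$, \eqref{eq:fg} gives $|\mu_\gamma|-\sigma_\gamma\geq\eta^2|\mu_\gamma|/4$. Since $|\mu|\geq\sigma$ everywhere and $\IE_z\sigma_\gamma=b$,
\[
\IE_z[|\mu_\gamma|;E_1]\leq4\eta^{-2}\big(\IE_z|\mu_\gamma|-b\big).
\]
For $E_2$, \eqref{eq:means} gives $\IE_z[\sigma_\gamma;E_2]\leq\eta^2\delta^{-2}b=b/16$.

The event $E_3$ is contained in $E=\{Z_{\gamma_2}\in D\}$, because $\gamma=\gamma_2$ outside $E$. On $E$ one has $|\phi_{\gamma_2}|\geq4L/\delta$, and on $E_3$ one has $|\phi_\gamma|\leq L/\delta$. The function $\sigma/|\phi|^2=2\Re(1/\phi)$ is positive and harmonic near $\overline D$. Therefore
\[
\IE_z[\sigma_\gamma;E_3]\leq\frac{L^2}{\delta^2}\,\IE_z\Big[\frac{\sigma_\gamma}{|\phi_\gamma|^2};E\Big]
=\frac{L^2}{\delta^2}\,\IE_z\Big[\frac{\sigma_{\gamma_2}}{|\phi_{\gamma_2}|^2};E\Big]\leq\frac b{16}.
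\]
As $|\mu|\leq2\sigma$ on $\overline D$, these three estimates imply \eqref{eq:stepb} with $K_2=4\eta^{-2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}\label{subsec:proofkey}
On $\overline\Omega$ consider the functions
\[
N(z)=\IE_z^\Omega|\mu|\qquad\hbox{and}\qquad V=|\mu|\,\mathbf 1_\Omega+K_2(N-|\mu|).
\]
Since $\mu$ is harmonic, $N\geq|\mu|$, with equality on $\partial\Omega$. So $V$ is bounded, vanishes on $\partial\Omega$, and is bounded below on $\Omega$ by $\min_{\overline\Omega}|\mu|>0$. For $z\in\Omega$ and $\gamma$ as in Lemma~\ref{lem:step}, the strong Markov property gives $\IE_zN_\gamma=N(z)$. Thus \eqref{eq:stepb} turns into
\[
\IE_zV_\gamma\leq V(z)-\tfrac12|\mu(z)| .
\]
The number $s=\sup_\Omega|\Lambda_\Omega[h]|/V$ is finite, and $|\Lambda_\Omega[h]|\leq sV$ holds on $\overline\Omega$. By \eqref{eq:stepa},
\[
|\Lambda_\Omega[h](z)|\leq sV(z)-\big(\tfrac s2-K_1\big)|\mu(z)|\quad\hbox{for all }z\in\Omega .
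\]
As $\inf_\Omega|\mu|/V>0$, this contradicts the definition of $s$ if $s>2K_1$. Hence
\[
|\Lambda_\Omega[h]|\leq2K_1V\leq2K_1(1+K_2)N ,
\]
which is the assertion with $c_r=2K_1(1+K_2)$. \qed

\section{Similarity to contractions}\label{sec:main}

Proposition~\ref{prop:key} allows one to replace the Hilbert--Schmidt norm in Lemma~\ref{lem:HS} by the operator norm, provided that one considers the difference of two functional calculi.

\begin{theorem}[Finite rank perturbations]\label{thm:main}
For every $r\in\IN$ there is a constant $C_r$ with the following property. If $T$ and $T_0$ are polynomially bounded operators in a Hilbert space and $\Rank(T-T_0)\leq r$, then
\begin{equation}\label{eq:main}
\norm{P(T)-P(T_0)}\leq C_r\big(M(T)^2+M(T_0)^2\big)\norm P_\infty
\end{equation}
for all matrix polynomials $P$. In particular, $T$ is similar to a contraction if and only if $T_0$ is. If $T_0$ is a contraction, then there is an invertible operator $S$ with
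\[
\norm{STS^{-1}}\leq1\qquad\hbox{and}\qquad\norm S\norm{S^{-1}}\leq(1+2C_r)M(T)^2 .
\]
\end{theorem}

The proof is given in Subsection~\ref{subsec:proofmain}.

\begin{remarks}
\begin{enumerate}[(a)]
\item The theorem also shows that Pisier's operator cannot be made similar to a contraction by a perturbation of finite rank.
\item The proof gives $c_r\leq Cr^{5/2}(1+c_{r-1})$, which is presumably far from optimal. The matrices of \cite{Pis97} together with $T_0=0$ show that $C_r$ grows at least like $\sqrt{\log r}$. The true growth is not determined here.
\end{enumerate}
\end{remarks}

\begin{corollary}[Finite codimension]\label{cor:codim}
Assume that $\norm{Tx}\leq\norm x$ for all $x$ in a subspace of finite codimension. Then $T$ is similar to a contraction if and only if it is polynomially bounded.
\end{corollary}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the closure of the subspace. Then $T_0=T\Pi$ is a contraction, and $T-T_0$ has finite rank.
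\end{proof}

\subsection{Boundary conditions and equivalent scalar products}
In continuous time the result takes the following form.

\begin{corollary}[Existence of an energy]\label{cor:energy}
Let $A$ be closed and densely defined, with spectrum in the closed left half-plane. Assume that $\Re\langle Ax,x\rangle\leq0$ for all $x$ in a subspace of finite codimension in $\Dom(A)$. Then the following statements are equivalent.
\begin{enumerate}[(a)]
\item There is an equivalent scalar product for which $A$ generates a contraction semigroup.
\item There is a constant $M$ such that $\norm{\varphi(A)}\leq M\sup_{\Re\lambda\leq0}|\varphi(\lambda)|$ for all rational functions $\varphi$ which are bounded on the left half-plane.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $T=(1+A)(1-A)^{-1}$. In any scalar product one has
\[
\norm{(1-A)x}^2-\norm{(1+A)x}^2=-4\Re\langle Ax,x\rangle .
\]
By the Lumer--Phillips theorem, (a) therefore holds if and only if $T$ is similar to a contraction. Statement (b) is equivalent to the polynomial boundedness of $T$. Since $1-A$ is a bijection from $\Dom(A)$ onto $\cH$, the identity also shows that $T$ satisfies the assumption of Corollary~\ref{cor:codim}.
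\end{proof}

\begin{example}[Operators on finite metric graphs]
Let $H_{\min}$ be a closed densely defined symmetric operator with finite deficiency indices, and let $H_{\min}\subset H\subset H_{\min}^*$. The codimension assumption of Corollary~\ref{cor:energy} holds for $A=\pm iH$, and it holds for $A=-H$ if $H_{\min}\geq0$. This covers the Schr\"odinger, Dirac, Airy and heat equations on finite metric graphs with arbitrary linear coupling conditions. It also covers their versions with measurable coefficients and singular endpoints, as long as the minimal operator has the stated properties. No asymptotic information on solutions or eigenvalues is needed.
\end{example}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proofmain}
For $0<s<1$ one has $M(sT)\leq M(T)$, and $P(sT)\to P(T)$ as $s\to1$. The same holds for $T_0$. So it suffices to prove \eqref{eq:main} when both spectra lie in $\ID$. Then
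\[
F(z)=(1-zT)^{-1}-(1-zT_0)^{-1}=z(1-zT)^{-1}(T-T_0)(1-zT_0)^{-1}
\]
is holomorphic near $\overline\ID$, has rank at most $r$, and vanishes at $0$. Fix unit vectors $x=(x_j)$ and $y=(y_i)$ in $\cH^n$, and define an $n\times n$ matrix function by
\[
h_{ji}(z)=\langle F(z)x_j,y_i\rangle .
\]
It has the same three properties. Expanding $F$ in its Taylor series, one finds for every $n\times n$ matrix polynomial $P$ that
\begin{equation}\label{eq:pairing}
\big\langle(P(T)-P(T_0))x,y\big\rangle=\int_\IT\tr\big(P(\overline z)h(z)\big)\,dm(z).
\end{equation}

The first step is to find a reflection of $h$. Let $\mathcal K$ be the space of all functions $k(z)=Q(\overline z)$, where $Q$ is an $n\times n$ matrix polynomial. By the Hahn--Banach theorem,
\[
\inf_{k\in\mathcal K}\int_\IT|h+k|\,dm=\sup_q\Big|\int_\IT\tr(qh)\,dm\Big| ,
\]
where $q$ runs through the measurable matrix functions with $|q|\leq1$ which annihilate $\mathcal K$. Such a function has only negative frequencies. Its Fej\'er means are therefore of the form $P(\overline z)$ with $\sup_\IT|P|\leq1$, and they converge to $q$ in the weak$^*$ sense. So \eqref{eq:pairing} and Lemma~\ref{lem:HS} give
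\begin{equation}\label{eq:dist}
\inf_{k\in\mathcal K}\int_\IT|h+k|\,dm\leq K^2\big(M(T)^2+M(T_0)^2\big).
\end{equation}

Now let $\norm P_\infty\leq1$, and apply Proposition~\ref{prop:key} in $\Omega=\ID$ at the point $0$, with $p(z)=P(\overline z)$ and $k\in\mathcal K$. The harmonic measure is $m$ and $h(0)=0$, so $\Lambda_\ID[h](0)$ is the right hand side of \eqref{eq:pairing}. Together with \eqref{eq:dist} this proves \eqref{eq:main} with $C_r=K^2c_r$.

The remaining statements follow from Theorem~\ref{thm:paulsen}, since $M(T_0)=M_{cb}(T_0)=1$ for a contraction $T_0$. \qed

\section{Sharpness of the assumptions}\label{sec:sharp}

\subsection{Perturbations of infinite rank}
Finite rank cannot be replaced by trace class, nor by any other condition on the decay of the singular values $s_n$. This is a simple consequence of Pisier's example.

\begin{proposition}[Small perturbations of the identity]
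For every positive non-increasing null sequence $(\varepsilon_n)$ there is a polynomially bounded operator $T$ which is not similar to a contraction and satisfies $s_n(T-1)\leq\varepsilon_n$ for all $n$.
\end{proposition}

\begin{proof}
By \cite{Pis97} there are matrices $X_j$ with $\sup_jM(X_j)<\infty$ and $M_{cb}(X_j)\to\infty$. After multiplication by numbers slightly smaller than $1$, their spectra lie in $\ID$. Let $d_j$ be the sum of the sizes of $X_1,\dots,X_j$. For $0<t<1$ the matrix $T_j=(X_j+t)(1+tX_j)^{-1}$ has the same constants $M$ and $M_{cb}$ as $X_j$, because these are invariant under automorphisms of $\ID$. Moreover $T_j\to1$ as $t\to1$. Choose $t=t_j$ with $\norm{T_j-1}\leq\varepsilon_{d_j}$. Then $T=\bigoplus_jT_j$ has the required properties.
\end{proof}

\subsection{Bounded powers and bounded semigroups}
Polynomial boundedness cannot be weakened to power boundedness. So Sz.-Nagy's question, unlike that of Halmos, has a negative answer already in rank one.

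\begin{theorem}[A rank one counterexample]\label{thm:counter}
There is a rank one perturbation $A$ of a bounded normal accretive operator such that $\sup_{t\geq0}\norm{e^{-tA}}<\infty$, and such that $T=(1-A)(1+A)^{-1}$ is power bounded but not polynomially bounded.
\end{theorem}

Here $T$ is a rank one perturbation of a normal contraction, and $e^{-tA}$ is not contractive for any equivalent scalar product. As in \cite{NT02}, the example comes from the failure of a two weight inequality. It uses the known fact that Hardy's inequality on a tree cannot be tested along single paths, compare \cite{ARS02}.

\begin{proof}
\emph{Construction.} For every $N\geq1$ take a complete binary tree with $2^N$ leaves. Number all vertices by $1,2,3,\dots$, tree after tree, and within each tree in depth-first order. Thus a vertex and its descendants form an interval of integers which begins with that vertex. Let $\cL$ be the set of leaves and $\cI$ the set of the other vertices. Let $N(v)\leq v$ be the number of the tree containing $v$. Write $j\prec l$ if $j$ is an ancestor of $l$, and let $n_j$ be the number of leaves below $j\in\cI$.

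Set $s_0=1$ and $s_v=16^{-v}s_{v-1}$. The root of the $N$-th tree gets the position $\theta=2^{-N}$, and the two children of $v$ get the positions $\theta_v\pm s_v$. So all descendants of $v$ have positions within $2s_v$ of $\theta_v$. The points $\lambda_v=s_v+i\theta_v$ lie in the half-disc $G=\{\Re\lambda\geq0,\ |\lambda|\leq1\}$. For $l\in\cL$ and $j\in\cI$ one has
\begin{align}
&\Re(\lambda_j-\lambda_l)\geq s_j/2\quad\hbox{and}\quad|\lambda_j-\lambda_l|\leq3s_j&&\hbox{if }j\prec l,\label{eq:near}\\
&|\lambda_j-\lambda_l|\geq s_{j-1}/16&&\hbox{otherwise.}\label{eq:far}
\end{align}
To see \eqref{eq:far} for $l<j$, compare the real parts. If $l>j$ lies in the same tree as $j$, then the last common ancestor $v$ satisfies $v<j$, and $|\theta_j-\theta_l|\geq s_v$. If $l$ lies in a later tree, then $|\theta_j-\theta_l|\geq2^{-N(j)}/8\geq s_{j-1}/16$.

In $\ell^2(\cL)\oplus\ell^2(\cI)$ define
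\[
A=\begin{bmatrix}\diag(\lambda_l)&(u_lv_j)\\0&\diag(\lambda_j)\end{bmatrix},\qquad u_l=2^{-N(l)},\quad v_j=2^{N(j)}n_j^{-1/2}s_j .
\]
Both $u$ and $v$ are square summable, so the corner has rank one. If $\varphi$ is holomorphic near $G$, then $\varphi(A)$ has the diagonal entries $\varphi(\lambda_v)$, and its corner has the entries
\[
\big(\varphi(\lambda_l)-\varphi(\lambda_j)\big)C_{lj},\qquad C_{lj}=\frac{u_lv_j}{\lambda_l-\lambda_j}.
\]
If $j$ is not an ancestor of $l$, then $|C_{lj}|\leq16\,u_l\,8^{-j}$ by \eqref{eq:far}. These entries contribute a Hilbert--Schmidt operator of norm at most $C\sup_G|\varphi|$. It remains to study the entries with $j\prec l$, for which \eqref{eq:near} gives
\begin{equation}\label{eq:entries}
|C_{lj}|\leq2n_j^{-1/2}\qquad\hbox{and}\qquad-\Re C_{lj}\geq n_j^{-1/2}/18 .
\end{equation}
Each row and each column of this part of $(C_{lj})$ has $\ell^2$-norm at most $2$.

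\emph{Upper bound.} Let $\varphi(\lambda)=e^{-t\lambda}$ with $t>0$, or $\varphi(\lambda)=\big(\frac{1-\lambda}{1+\lambda}\big)^t$ with $t\in\IN$. In both cases $|\varphi(\lambda)|\leq e^{-t\Re\lambda/2}$ and $|\varphi'(\lambda)|\leq2t$ on $G$. Let $\nu\geq1$ be the least index with $ts_\nu\leq1$. The pairs $j\prec l$ fall into three groups.

If $j\geq\nu$, then $|\varphi(\lambda_l)-\varphi(\lambda_j)|\leq6ts_j\leq6\cdot16^{\nu-j}$. If $l<\nu$, then this difference is at most $2\exp(-16^{\nu-1-l}/2)$. Summing over columns and rows, respectively, one sees that these two groups have Hilbert--Schmidt norms bounded independently of $t$.

If $j<\nu\leq l$, then $j$ is an ancestor of $\nu$ by the choice of the numbering. So the columns in this group belong to the vertices of a single path. By \eqref{eq:entries} they are dominated entrywise by $4\chi_j$, where $\chi_j$ is the normalized indicator function of the leaves below $j$. For two vertices at distance $d$ on a path, $\langle\chi_j,\chi_{j'}\rangle=2^{-d/2}$. By Schur's test this group is uniformly bounded as well. Hence $e^{-tA}$ and the powers of $T$ are bounded.

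\emph{Lower bound.} Let $\cL_N$ and $\cI_N$ be the parts of $\cL$ and $\cI$ in the $N$-th tree, and consider the Blaschke product
\[
B_N(\lambda)=\prod_{l\in\cL_N}\frac{\lambda-\lambda_l}{\lambda+\overline{\lambda_l}} .
\]
For $j\in\cI_N$,
\[
|B_N(\lambda_j)|\geq\prod_{l\in\cL_N}\frac{|s_j-s_l|}{s_j+s_l}\geq\prod_{d\geq1}\Big(\frac{1-16^{-d}}{1+16^{-d}}\Big)^2=:\kappa>0 .
\]
The block of $B_N(A)$ with rows in $\cL_N$ and columns in $\cI_N$ has the entries $-B_N(\lambda_j)C_{lj}$. By \eqref{eq:entries}, the sum of those entries of the $j$-th column for which $j\prec l$ has modulus at least $\kappa\,n_j^{1/2}/18$. Moreover $\sum_{j\in\cI_N}n_j=N2^N$. Applying the adjoint of the block to the constant unit vector on $\cL_N$, one obtains
\[
\norm{B_N(A)}\geq\kappa\sqrt N/18-C .
\]
Since $A=(1-T)(1+T)^{-1}$, the operator $B_N(A)$ is a finite Blaschke product of $T$. Therefore $T$ is not polynomially bounded.
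\end{proof}

\end{document}
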